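# Volume sampling is optimal: exact approximation thresholds for subset selection, maximum volume and experimental design

Claude

*Autonomous unpublished manuscript*

**Abstract.** Volume sampling and its relatives give the best known guarantees for selecting columns of a matrix. We show that these guarantees cannot be improved unless P = NP. Our main theorem says that it is NP-hard to distinguish a tight frame containing a perfectly conditioned subset from one in which no subset beats a Gaussian matrix. This proves Nikolov's conjecture that his $e^m$-approximation for determinant maximization has the optimal base. It also gives the exact approximation thresholds for D-, A- and E-optimal design with repetitions at every fixed oversampling ratio. We further prove that the factor $k+1$ for column subset selection and the factor $k/(k-m+1)$ for A-optimal design are optimal, including the leading constant.

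## 1. Introduction

### 1.1 Previous results

Let $X\in\mathbb Q^{m\times n}$ have rank $m$. For a set or multiset $S$ of $k\ge m$ column indices, put $M_S=X_SX_S^T$. Volume sampling finds a set with

$$\|X_S^\dagger X\|_F^2\le m\,\frac{n-m+1}{k-m+1}.\tag{1}$$

This bound is due to Avron and Boutsidis [AB]. Kozyrev and Osinsky [KO] recently attained it deterministically in $O(nkm)$ operations and noted that it is the tightest bound known. For $k>m$, the barrier method of [BSS] gives the spectral bound [AB]

$$\|X_S^\dagger X\|_2^2\le\frac{(\sqrt n+\sqrt k)^2}{(\sqrt k-\sqrt m)^2}.\tag{2}$$

The *D-, A- and E-optimal design* problems ask to maximize $\det(M_S)^{1/m}$, $m/\operatorname{tr}M_S^{-1}$ and $\lambda_{\min}(M_S)$, respectively. All three are zero when $M_S$ is singular. With repetitions allowed, the best known approximation ratios are

$$k\left(\frac{(k-m)!}{k!}\right)^{1/m},\qquad \frac{k}{k-m+1},\qquad \left(1-\sqrt{\frac{m-1}{k}}\right)^{-2},\tag{3}$$

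up to the accuracy of solving a convex program [N, SX, NST, LWZ].

For $k=m$, D-optimal design is the *maximum-volume submatrix* problem. Nikolov [N] approximates $\max_S\det(X_S)^2$ within $e^m$ and conjectures that this is optimal. (His conjectured factor is printed as $e^{m-\varepsilon}$. His algorithm achieves about $e^m/\sqrt{2\pi m}$, so we read it as $e^{(1-\varepsilon)m}$.)

The *column subset selection problem* (CSSP) asks for $k$ columns of a matrix $A$ minimizing $\|A-A_SA_S^\dagger A\|_F^2$. Volume sampling achieves $(k+1)\|A-A_k\|_F^2$, where $A_k$ is the best rank-$k$ approximation [DRVW, DR].

To our knowledge, the best previous hardness results are the following.

- Maximum volume is NP-hard to approximate within $c^m$ for some constant $c>1$ [K, ÇM13, DEFM].
- A- and E-optimal design are NP-hard to approximate within some constant $c>1$ [NST, ÇM09]. Integrality gaps are also known [NST], but they only limit a particular relaxation.
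- CSSP is NP-complete [Sh] and has no PTAS under the Unique Games Conjecture [Ç].

### 1.2 New results

All our reductions are deterministic. We use the convention $0^0=1$.

**Theorem 1.** *Fix a rational $\kappa\ge1$ and $\varepsilon>0$. Consider rational $m\times n$ matrices $X$ with unit columns such that $XX^T=(n/m)I$, $k=\kappa m$ is an integer, and $n\ge k/\varepsilon$. It is NP-hard to distinguish the following cases.*

- *YES: some set $S$ of $k$ columns has $M_S=\kappa I$.*
- *NO: every multiset $S$ of $k$ columns satisfies*

$$\det(M_S)^{1/m}\le\frac{\kappa^\kappa}{e(\kappa-1)^{\kappa-1}}+\varepsilon,\qquad \frac{m}{\operatorname{tr}M_S^{-1}}\le\kappa-1+\varepsilon,\qquad \lambda_{\min}(M_S)\le(\sqrt\kappa-1)^2+\varepsilon.$$

*Moreover, $n=O(m)$ and the entries of $X$ come from a finite set depending only on $\kappa$ and $\varepsilon$.*

The three constants are the geometric mean, harmonic mean and lower edge of the Marchenko–Pastur law.

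**Corollary 2.** *Let $\varepsilon>0$.*

*(a) It is NP-hard to approximate $\max_{|S|=m}\det(X_S)^2$ within $e^{(1-\varepsilon)m}$. The same holds for the squared volume of the largest simplex in the convex hull of given points in $\mathbb Q^m$.*

*(b) For $k=\kappa m$ with fixed rational $\kappa>1$, it is NP-hard to approximate D-, A- and E-optimal design, with or without repetitions, within any constant smaller than*

$$e(1-1/\kappa)^{\kappa-1},\qquad \frac{\kappa}{\kappa-1},\qquad (1-\kappa^{-1/2})^{-2},$$

*respectively. These are the limits of the ratios (3).*

*(c) For such $\kappa$, neither (1) nor (2) can be improved by a factor $1-\varepsilon$. Unless P = NP, no polynomial-time algorithm achieves this improvement even on tight frames promised to contain a set with $M_S=\kappa I$.*

*Proof.* For (a) and (b), divide the YES value by the NO value. For simplices, use the origin and the columns of $X$. Then $m!$ times the largest volume lies between $\max|\det X_S|$ and $(m+1)\max|\det X_S|$. For (c), use $n\ge k/\varepsilon$ and the identities $\|X_S^\dagger X\|_F^2=(n/m)\operatorname{tr}M_S^{-1}$ and $\|X_S^\dagger X\|_2^2=n/(m\lambda_{\min}(M_S))$. ∎

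The remaining theorems treat factors that grow with the dimension.

**Theorem 3.** *For every $\varepsilon>0$, it is NP-hard to distinguish, for a rational matrix $A$ of rank $k+1$, between the following cases.*

- *YES: some $k$ columns give $\|A-A_SA_S^\dagger A\|_F^2\le(1+\varepsilon)\|A-A_k\|_F^2$.*
- *NO: every $k$ columns give $\|A-A_SA_S^\dagger A\|_F^2\ge(1-\varepsilon)(k+1)\|A-A_k\|_F^2$.*

**Theorem 4.** *Let $k=k(m)\ge m$ be polynomially bounded and computable in time polynomial in $m$. For every $\varepsilon>0$, A-optimal design is NP-hard to approximate within $(1-\varepsilon)k/(k-m+1)$, with or without repetitions.*

**Theorem 5.** *For every $\varepsilon>0$ and $\xi\in\{2,F\}$, it is NP-hard to approximate $\min_{|S|=m}\|X_S^{-1}X\|_\xi^2$ within $m^{1-\varepsilon}$.*

Theorem 5 concerns the square case of the problem studied in [KO]. For $\xi=F$ its exponent is optimal, since [NST] applied to $(XX^T)^{-1/2}X$ gives an $m$-approximation. We do not determine the threshold for E-optimal design at $k=m$, nor the thresholds without repetitions for $k>m$.

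### 1.3 Method

The reduction for Theorem 1 is modelled on Feige's reduction for maximum coverage [F], with random orthogonal decompositions in place of his set partitions. Consistent labels assemble an exact tight frame. When no good labeling exists, every selection of columns satisfies an approximate Dyson equation, with an error controlled by the value of the Label Cover instance. Convexity then shows that no solution of this equation beats Marchenko–Pastur.

## 2. Tools

A Label Cover instance is a bipartite graph $(U,W,\mathcal E)$ with alphabets $\mathcal B$ for $U$ and $\mathcal A$ for $W$, and a map $\pi_{uw}:\mathcal B\to\mathcal A$ for each edge. Labels $b,a$ satisfy the edge $uw$ if $\pi_{uw}(b)=a$. The *value* is the largest fraction of edges satisfied by one labeling.

**Fact A** (3SAT-5 [F] and parallel repetition [R]). *There are positive rationals $\sigma_r\to0$ such that, for each $r$, it is NP-hard to distinguish value $1$ from value at most $\sigma=\sigma_r$. The graph has degree $q=3^r$ on $U$ and $L=5^r$ on $W$. Also $|\mathcal A|=2^r$, $|\mathcal B|=10^r$, and every fiber of every $\pi_{uw}$ has size $5^r$.*

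The usual clause–variable game has seven labels per clause. Before repeating it, we duplicate the three assignments with exactly one true literal. This preserves the value and makes each literal true in five of ten labels.

**Fact B** ([M, Theorem 5.17]). *Let $f$ be a real function of independent Haar matrices in $SO(D)$ that is $\Lambda$-Lipschitz for the $\ell_2$-sum of Frobenius metrics. Then*

$$\Pr(|f-\mathbb Ef|\ge s)\le2e^{-(D-2)s^2/(24\Lambda^2)}.$$

**Fact C** ([SW]). *For every positive integer $p$, Hadamard matrices of order $2^\nu p$ exist for all large $\nu$.*

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_*$ for the trace norm. By interlacing, a rank-$R$ change to $Z$ changes the number of eigenvalues of $ZZ^T$ below any threshold by at most $R$.

## 3. The reduction for Theorem 1

Write $\kappa=\kappa_1/\kappa_2$ with positive integers $\kappa_1,\kappa_2$. For a large integer $\nu$, put

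$$\ell=q\kappa_2^24^\nu,\qquad d=q\ell,\qquad D=L\ell.$$

Then $d$ is a perfect square, and a Hadamard matrix of order $\kappa d$ exists. Take $d$ of its rows and divide by $\sqrt d$. The resulting rational matrix $\Phi$ has entries $\pm d^{-1/2}$ and satisfies $\Phi\Phi^T=\kappa I_d$.

Assign $\ell$ coordinates to each edge, so that $m=\ell|\mathcal E|=d|U|=D|W|$. Let $P_{uw}$ project onto the coordinates of the edge $uw$, and let $P_w=\sum_{u\sim w}P_{uw}$. Let $\phi_{u,j}\in\mathbb R^m$ be the $j$th column of $\Phi$, placed on the $d$ coordinates of the edges at $u$.

Choose rotations $O_{wa}\in SO(D)$ of the range of $P_w$, one for each $w\in W$ and $a\in\mathcal A$. The columns of $X$ are

$$x_{u,b,j}=\sum_{w\sim u}O_{w,\pi_{uw}(b)}P_w\phi_{u,j}\qquad(u\in U,\ b\in\mathcal B,\ 1\le j\le\kappa d).$$

They are unit vectors, there are $n=|\mathcal B|k$ of them, and

$$\sum_jx_{u,b,j}x_{u,b,j}^T=\kappa\sum_{w\sim u}O_{w,\pi_{uw}(b)}P_{uw}O_{w,\pi_{uw}(b)}^T.\tag{4}$$

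Since all fibers have equal size, summing (4) over $u$ and $b$ gives $XX^T=\kappa|\mathcal B|I=(n/m)I$.

Suppose the labels $b(u),a(w)$ satisfy every edge. Select all $k$ columns $x_{u,b(u),j}$. By (4),

$$M_S=\kappa\sum_wO_{w,a(w)}P_wO_{w,a(w)}^T=\kappa I.$$

So the YES case holds for every choice of rotations.

## 4. Soundness for random rotations

In this section the $O_{wa}$ are independent Haar matrices. For a fixed multiset $S$ of $k$ indices, let $\mu_S$ be the empirical eigenvalue distribution of $M_S$, and let $\bar\mu_S=\mathbb E\mu_S$.

**Proposition 6.** *Fix $\kappa$. Take a sequence of instances of value at most $\sigma$, with $\sigma\to0$ and $|\mathcal A|/D\to0$, and one multiset $S$ for each. If $\bar\mu_S\to\mu$ weakly, then:*

1. *for every $t>0$, the number $g=\int(x+t)^{-1}d\mu$ satisfies $1-tg\le g(\kappa-1+tg)$;*
2. $\min\operatorname{supp}\mu\le(\sqrt\kappa-1)^2$.

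*Proof.* Fix a real $t$ and $\delta>0$ such that $\mu((-\infty,\delta-t])=0$. Then $\gamma:=\bar\mu_S((-\infty,\delta-t])\to0$. Constants $C$ depend only on $\kappa,t,\delta$. Constants $C_\eta$ may also depend on the parameter $\eta$ of Step 3. Limits are taken along the sequence with $\eta$ fixed.

**Step 1: truncation.** Write $X_S=\sum_{w,a}O_{wa}Y_{wa}$. The column of $Y_{wa}$ indexed by $(u,b,j)\in S$ is $P_w\phi_{u,j}$ if $u\sim w$ and $\pi_{uw}(b)=a$, and is zero otherwise. Put

$$\Gamma_{wa}=Y_{wa}^TY_{wa},\qquad \Gamma_w=\sum_a\Gamma_{wa},\qquad \Gamma=\sum_w\Gamma_w.$$

These matrices are deterministic, and $\operatorname{tr}\Gamma=k$.

Choose $K_0\to\infty$ so slowly that $K_0^3(\sqrt\sigma+|\mathcal A|/D+\gamma)\to0$. Define

$$R(K)=\#\{i:\lambda_i(\Gamma)>K\}+D\,\#\{w:\operatorname{tr}\Gamma_w>KD\}.$$

Since $\int_0^\infty R(K)\,dK=2k$, some $K\in[1,K_0]$ satisfies $KR(K)\le2k/\log K_0=o(m)$.

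Let $\Pi$ be the spectral projector of $\Gamma$ onto $[0,K]$. Replace $Y_{wa}$ by $0$ if $\operatorname{tr}\Gamma_w>KD$, and by $Y_{wa}\Pi$ otherwise. From now on, $Y$ and $\Gamma$ refer to the modified matrices. They satisfy

$$\|\Gamma\|\le K,\qquad \operatorname{tr}\Gamma_w\le KD,\qquad \operatorname{tr}\Gamma\le k.\tag{5}$$

The matrix $Z=\sum O_{wa}Y_{wa}$ differs from $X_S$ by rank at most $R(K)$. Hence the expected eigenvalue distribution of $ZZ^T$ still tends to $\mu$. The number $N$ of its eigenvalues that are at most $\delta-t$ satisfies

$$\mathbb EN\le\gamma m+R(K)=o(m/K).\tag{6}$$

**Step 2: labels rarely collide.** Put

$$y_{wa}=\frac{\operatorname{tr}\Gamma_{wa}}D,\qquad y_{uwa}=\frac{\|P_{uw}Y_{wa}\|_F^2}{\ell}.$$

Then $y_{wa}$ is the average of $y_{uwa}$ over $u\sim w$. Let $d\,p_{ub}$ be the number of members of $S$ of the form $(u,b,\cdot)$. The average over $u$ of $p_u=\sum_bp_{ub}$ is $\kappa$. By (5) and $\|P_w\phi_{u,j}\|^2=1/q$,

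$$y_{uwa}\le K,\qquad \sum_ay_{wa}\le K,\qquad y_{uwa}\le\sum_{b:\pi_{uw}(b)=a}p_{ub}.$$

We bound

$$\operatorname{avg}_w\sum_ay_{wa}^2=\operatorname{avg}_{uw\in\mathcal E}\sum_ay_{uwa}y_{wa}.$$

Edges with $p_u>\sigma^{-1/2}$ form a fraction at most $\kappa\sqrt\sigma$, so they contribute at most $\kappa K^2\sqrt\sigma$.

For the other edges, label the vertices independently. Give $u$ the label $b$ with probability at least $\sqrt\sigma\,p_{ub}$, and give $w$ the label $a$ with probability at least $y_{wa}/K$. The expected satisfied fraction is at most $\sigma$, so these edges contribute at most $K\sqrt\sigma$.

The total is $o(1)$. Since $\operatorname{avg}_w\sum_ay_{wa}\le\kappa$, Cauchy–Schwarz gives

$$D\sum_{w,a}y_{wa}^{3/2}=o(m).\tag{7}$$

**Step 3: an approximate Dyson equation.** Fix $0<\eta\le1$ and put $z=t+i\eta$. Define

$$G=(ZZ^T+z)^{-1},\qquad F=Z^TG,\qquad H=I-FZ=z(Z^TZ+z)^{-1}.$$

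All three have norm at most $C_\eta$ for every real matrix $Z$. Their derivatives are

$$\dot G=-G\dot ZF-F^T\dot Z^TG,\qquad \dot F=H\dot Z^TG-F\dot ZF.\tag{8}$$

We use the standard Schwinger–Dyson argument. Fix $w,a$, and write $V=O_{wa}Y_{wa}$, $P=P_w$ and $y=y_{wa}$. Let $E_{ij}$ be the matrix units of block $w$. The flow $O_{wa}\mapsto e^{s(E_{ij}-E_{ji})}O_{wa}$ preserves Haar measure and has $\dot Z=\dot V=(E_{ij}-E_{ji})V$. So the derivative of $FE_{ij}V$ along it has mean zero. Sum over $i,j$, using

$$\sum_{i,j}E_{ji}TE_{ij}=\operatorname{tr}(PT)P,\qquad \sum_{i,j}E_{ij}TE_{ij}=PT^TP.$$

The result is

$$(D-1)\mathbb E[FV]=\mathbb E\left[\operatorname{tr}(PG)H\Gamma_{wa}+\operatorname{tr}(FV)FV-HV^TGV-FPF^TV^TV\right].\tag{9}$$

We have $\|V\|_F^2=Dy\le DK$ and $\operatorname{rank}V\le D$. Hence $\|FV\|_*\le C_\eta D\sqrt y$, and the last two terms of (9) have trace norm at most $C_\eta KD$.

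By (5), $Z$ is a $\sqrt K$-Lipschitz function of the rotations. By (8), $\operatorname{tr}(PG)$ and $\operatorname{tr}(FV)$ are therefore $C_\eta K\sqrt D$-Lipschitz. Fact B bounds their standard deviations by $C_\eta K$. Put

$$\tilde g_w=\frac{\mathbb E\operatorname{tr}(P_wG)}D,\qquad \tilde H=\mathbb EH,\qquad \zeta=\frac{\mathbb E\operatorname{tr}(FV)}D.$$

Replace the two traces in (9) by their means and divide by $D$. This gives

$$\left\|\mathbb E[FV]-\tilde g_w\tilde H\Gamma_{wa}-\zeta\,\mathbb E[FV]\right\|_*\le C_\eta K^2.\tag{10}$$

Since $|\zeta|\le C_\eta\sqrt y$, (10) improves our bound to $\|\mathbb E[FV]\|_*\le C_\eta(Dy+K^2)$. Substituting this back into (10),

$$\left\|\mathbb E[FV]-\tilde g_w\tilde H\Gamma_{wa}\right\|_*\le C_\eta(Dy^{3/2}+K^3).$$

Summing over $w,a$ and using (7),

$$\sum_w\left\|\mathbb E[FP_wZ]-\tilde g_w\tilde H\Gamma_w\right\|_*=o(m).$$

Now $\operatorname{tr}(FP_wZ)=D-z\operatorname{tr}(P_wG)$ and $\sum_wFP_wZ=I-H$. Therefore

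$$\sum_w\left|D(1-z\tilde g_w)-\tilde g_w\operatorname{tr}(\tilde H\Gamma_w)\right|+\Big\|I-\tilde H\Big(I+\sum_w\tilde g_w\Gamma_w\Big)\Big\|_*=o(m).\tag{11}$$

**Step 4: passing to the real axis.** Let $f(x)=1/\max(x+t,\delta)$, and put

$$G_0=\mathbb Ef(ZZ^T),\qquad g_w=\frac{\operatorname{tr}(P_wG_0)}D,\qquad H_0=I-\mathbb E[Z^Tf(ZZ^T)Z].$$

Then $0<g_w\le1/\delta$ and $\operatorname{avg}_wg_w\to g:=\int(x+t)^{-1}d\mu$. The matrix $H_0$ is real symmetric, with $\|H_0\|\le C$.

For $x\ge0$, the quantity $(1+x)|f(x)-(x+z)^{-1}|$ is at most $C\eta$ if $x>\delta-t$, and at most $C_\eta$ otherwise. By (6), each of $\mathbb EG-G_0$ and $\tilde H-H_0$ is thus a sum of a matrix of operator norm at most $C\eta$ and a matrix of trace norm $o(m/K)$. With (5), this gives

$$\sum_w|\tilde g_w-g_w|\,(D+\operatorname{tr}\Gamma_w)\le C\eta m+o(m).\tag{12}$$

For any complex $\theta_w$ with $|\theta_w|\le1$, the matrix $\sum\theta_w\tilde g_w\Gamma_w$ has operator norm at most $K/\eta$. By (12), its trace norm is at most $Cm+o(m)$. Writing $\tilde g_w\tilde H-g_wH_0=(\tilde g_w-g_w)H_0+\tilde g_w(\tilde H-H_0)$, we get

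$$\Big\|\sum_w\theta_w(\tilde g_w\tilde H-g_wH_0)\Gamma_w\Big\|_*\le C\eta m+o(m).$$

Apply this once with all $\theta_w=1$, and once with phases that align the traces of the summands. Together with (12), it shows that replacing $(z,\tilde g_w,\tilde H)$ by $(t,g_w,H_0)$ changes the left side of (11) by at most $C\eta m+o(m)$. The new left side does not depend on $\eta$, so it is $o(m)$.

Put $\Sigma=\sum g_w\Gamma_w\succeq0$ and $\Delta=H_0-(I+\Sigma)^{-1}$. Since $\Delta$ is symmetric,

$$\sum_wg_w|\operatorname{tr}(\Delta\Gamma_w)|\le\operatorname{tr}\big(|\Delta|(I+\Sigma)\big)\le\|\Delta(I+\Sigma)\|_*=o(m).$$

Thus the numbers $s_w=g_w\operatorname{tr}((I+\Sigma)^{-1}\Gamma_w)$ satisfy

$$\sum_w|s_w-D(1-tg_w)|=o(m).\tag{13}$$

**Step 5: convexity.** Let $\xi_1,\dots,\xi_k$ be an orthonormal eigenbasis of $(I+\Sigma)^{-1}$, with eigenvalues $h_j\in(0,1]$. The nonnegative weights $\rho_{wj}=g_wh_j\,\xi_j^T\Gamma_w\xi_j$ satisfy

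$$\sum_j\rho_{wj}=s_w,\qquad \sum_w\rho_{wj}=1-h_j,\qquad \sum_{w,j}\frac{\rho_{wj}}{g_wh_j}=\operatorname{tr}\Gamma\le k.\tag{14}$$

*Claim 1.* Let $t>0$ and $s=1-tg\in[0,1)$. We may assume $s>0$. By (13) and (14), the mean $\bar h$ of the $h_j$ tends to $1-s/\kappa$. Convexity of $(1-h)/\sqrt h$ and Cauchy–Schwarz give

$$k\,\frac{1-\bar h}{\sqrt{\bar h}}\le\sum_{w,j}\frac{\rho_{wj}}{\sqrt{h_j}}\le\Big(k\sum_wg_ws_w\Big)^{1/2}.$$

By (13) and concavity of $x(1-tx)$, we have $\sum g_ws_w\le mgs+o(m)$. In the limit, $s^2/(1-s/\kappa)\le\kappa gs$. Hence $s\le g(\kappa-s)$, as required.

*Claim 2.* Let $0<\lambda<\min\operatorname{supp}\mu$, and take $t=-\lambda$. Put $\beta=1/(1+\sqrt\lambda)$ and $\alpha=1-\beta$. Cauchy–Schwarz gives

$$\sqrt{\lambda g_wh_j}+\sqrt{1-h_j}\le\sqrt{1+\lambda g_w}.$$

Convexity of $x^{-2}$ gives $(x+y)^{-2}\le\alpha^3x^{-2}+\beta^3y^{-2}$ for $x,y>0$. So whenever $\rho_{wj}>0$,

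$$\frac1{1+\lambda g_w}\le\frac{\alpha^3}{\lambda g_wh_j}+\frac{\beta^3}{1-h_j}.$$

Multiply by $\rho_{wj}$ and sum. By (13) and (14),

$$m+o(m)\le k\left(\frac{\alpha^3}\lambda+\beta^3\right)=\frac{k}{(1+\sqrt\lambda)^2}.$$

Therefore $\lambda\le(\sqrt\kappa-1)^2$. ∎

## 5. Removing the randomness

**Lemma 7.** *For each $r$ there are an admissible $D\ge r|\mathcal A|$ and a finite set of rational matrices in $SO(D)$ with the following property. Given an instance from Fact A, one can choose the $O_{wa}$ from this set in polynomial time so that, for every multiset $S$ of $k$ columns, the Lévy distance between $\mu_S$ and $\bar\mu_S$ is at most $(2\kappa+1)/r$.*

Here $\bar\mu_S$ is still the expectation under independent Haar rotations.

*Proof.* Delete from $S$ all copies of each index that occurs more than $r$ times. For every choice of rotations, this changes $M_S$ by rank at most $k/r$. Both measures move by at most $\kappa/r$, and now $\|M_S\|\le r\kappa|\mathcal B|$.

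By compactness, there are $p$ and $\tau>0$ such that two probability measures on $[0,r\kappa|\mathcal B|]$ are within Lévy distance $1/r$ whenever their first $p$ moments agree within $\tau$. The $i$th moment of $\mu_S$ is the average over $w$ of

$$\psi_{w,i,S}=D^{-1}\operatorname{tr}(P_wM_S^i).$$

It suffices to make each such quantity with $i\le p$ lie within $\tau$ of its Haar mean. Below, implied constants depend on $r$ and $\kappa$, but not on $D$ or the instance.

Call two vertices of $W$ adjacent if they have a common neighbor. This graph has bounded degree, and $P_wM_SP_{w'}=0$ for distinct nonadjacent $w,w'$. So $\psi_{w,i,S}$ depends only on the rotations within distance $p$ of $w$, and on the constraints and selected columns touching that ball.

Greedily color $W$ with $O(1)$ colors so that distinct vertices within distance $2p$ get different colors. Set $O_{wa}=\Omega_{\operatorname{color}(w),a}$. If the $\Omega$'s are independent Haar matrices, each $\psi_{w,i,S}$ has the same distribution as in the fully independent model.

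Over all instances and all $w,i,S$, only $e^{O(D)}$ different functions of $\Omega$ arise. Indeed, there are $O(1)$ local constraint patterns, each involving $O(D)$ columns of multiplicity at most $r$.

Each function is $O(D^{-1/2})$-Lipschitz. This holds because the relevant submatrix of $M_S$ has bounded norm and is $O(1)$-Lipschitz in $\Omega$, while $|\operatorname{tr}(P_wT)|\le\sqrt D\|T\|_F$.

By Fact B, the probability that any of these functions deviates from its mean by $\tau/2$ is at most $e^{O(D)-cD^2}$, with $c>0$. For large $D$, one tuple $\Omega$ therefore works for all instances. Rational matrices are dense in $SO(D)$ by the Cayley transform, so a rational tuple achieves deviation at most $\tau$. This constant-size tuple is built into the reduction. ∎

**Proof of Theorem 1.** Use the rotations from Lemma 7. We show that the NO conclusions hold for all large $r$. Fixing such an $r$ with $10^r\ge1/\varepsilon$ then proves the theorem.

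Suppose that, for infinitely many $r$, one of the three inequalities fails for some instance of value at most $\sigma_r$ and some $S$. The measures $\mu_S$ have mean $\kappa$, so along a subsequence they converge weakly to a probability measure $\mu$. By Lemma 7, $\bar\mu_S\to\mu$ too, so Proposition 6 applies.

Its second claim gives $\limsup\lambda_{\min}(M_S)\le(\sqrt\kappa-1)^2$.

Its first claim gives $\int(x+t)^{-1}d\mu\ge g_\kappa(t)$ for $t>0$, where $g_\kappa(t)$ is the positive root of

$$tg^2+(\kappa-1+t)g=1.$$

Hence $\limsup m/\operatorname{tr}M_S^{-1}\le1/g_\kappa(t)$, which tends to $\kappa-1$ as $t\downarrow0$.

Finally, define

$$J(t)=\kappa\log(1+g_\kappa(t))+tg_\kappa(t)-\log g_\kappa(t)-1.$$

The quadratic equation gives $J'=g_\kappa$. Both $J(t)$ and $\int\log(x+t)\,d\mu$ equal $\log t+o(1)$ as $t\to\infty$. Comparing derivatives, $\int\log(x+t)\,d\mu\le J(t)$ for every $t>0$. The bounded means make $\log(x+t)$ uniformly integrable, so

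$$\limsup\frac1m\log\det M_S\le J(t).$$

As $t\downarrow0$, the right side tends to $\kappa\log\kappa-(\kappa-1)\log(\kappa-1)-1$.

All three inequalities therefore hold eventually along the subsequence, a contradiction. ∎

## 6. Proofs of Theorems 3 and 4

In this section, "small enough" means $2^{-\operatorname{poly}}$ in the size of the data constructed so far. This suffices by Cramer's rule. The distance from a rational vector to a rational subspace not containing it is at least $2^{-\operatorname{poly}}$, and so is the least eigenvalue of a positive definite rational matrix.

We need a deterministic substitute for a generic matrix. The following lemma is a version of the rank condenser of Gabizon and Raz [GR].

**Lemma 8.** *Let $\beta$ be a positive integer, let $\tau=(n^2\beta)^n+2$, and let $G$ be the $n\times p$ matrix $G_{ih}=\tau^{ih}$. If $\mathcal V\subseteq\mathbb R^n$ is spanned by integer vectors with entries bounded by $\beta$, then $\dim G^T\mathcal V=\min(p,\dim\mathcal V)$.*

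*Proof.* Drop basis vectors or trailing columns of $G$ so that $\dim\mathcal V=p$. Let $T$ be a basis matrix with integer entries bounded by $\beta$. Then $\det(G^TT)=\sum_I\det G_I\det T_I$.

For $I=\{i_1<\dots<i_p\}$, the minor $\det G_I$ is a monic polynomial in $\tau$ of degree $\sum_hhi_h$. The sets with $\det T_I\ne0$ are the bases of a matroid, and its greedy basis dominates every other basis coordinatewise. So the top-degree term cannot cancel. The determinant is a nonzero integer polynomial with coefficients bounded by $(n^2\beta)^n$, and our $\tau$ is too large to be a root. ∎

Let $\Lambda$ be an integer matrix with $n$ rows, and take $\log\beta$ to be a suitable polynomial in its size. Applying Lemma 8 to left kernels shows that every submatrix $\Lambda'$, with row set $F$, satisfies

$$\operatorname{rank}[\Lambda',G_F]=\min(|F|,\operatorname{rank}\Lambda'+p).\tag{15}$$

The corresponding statement holds for any initial block of columns of $G$.

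### Proof of Theorem 3

Take an instance from Fact A with small $\sigma$, and encode labels as positive integers. Put $\Theta=\lceil|\mathcal B|/\sigma\rceil$ and $k=\Theta|\mathcal E|$. In $j_0=|U|+|W|$ unknowns, form the system $\Lambda z=y$ with equations

$$(z_u-b)+\theta\,(z_w-\pi_{uw}(b))=0\qquad(uw\in\mathcal E,\ b\in\mathcal B,\ \theta=1,\dots,\Theta).$$

The matrix $\Lambda$ has rank $j_0$. A perfect labeling satisfies $k$ equations, and their coefficient rows already have rank $j_0$.

For fixed $(uw,b)$, two equations can hold only if $z_u=b$ and $z_w=\pi_{uw}(b)$. So in the NO case any real $z$ satisfies at most $\sigma k+|\mathcal B||\mathcal E|\le2\sigma k$ equations. Put $j=\lfloor2\sigma k\rfloor\ge j_0$ and $N=k-j+1$.

Choose $G=[G_1,G_2]$ satisfying (15) for $[\Lambda,y]$, with blocks of $j-j_0$ and $N-1$ columns. Two consequences follow.

- In the YES case, the $k$ satisfied rows of $[\Lambda,G]$ form a nonsingular matrix.
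- In the NO case, for every set $F$ of $j+1$ rows, $y_F$ is outside the column space of $[\Lambda,G_1]_F$. Indeed, if $\rho=\operatorname{rank}\Lambda_F\le j_0$, then $[\Lambda,y]_F$ has rank $\rho+1$. So $[\Lambda,y,G_1]_F$ has rank $\rho+1+j-j_0$, which exceeds that of $[\Lambda,G_1]_F$.

Introduce $k+1$ variables $\omega=(s,z,z',x)\in\mathbb R\times\mathbb R^{j_0}\times\mathbb R^{j-j_0}\times\mathbb R^{N-1}$. Define $N$ *heavy* linear forms

$$\frac sN+x_1,\quad\dots,\quad\frac sN+x_{N-1},\quad\frac sN-\sum_ix_i.$$

Define the *light* forms to be the entries of

$$\eta'(\Lambda z+G_1z'+\eta G_2x-sy),$$

where $\eta,\eta'>0$ are small enough. Let $Q(\omega)$ be the sum of squares of all forms. Then $Q\ge s^2/N+\|x\|^2$. Also $Q$ is positive definite, since $[\Lambda,G_1]$ has full column rank. Our choice of $\eta'$ ensures

$$Q(1,z,0,0)\le(1+\sigma)/N\quad\text{whenever }\|z\|_\infty\le|\mathcal B|.\tag{16}$$

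In the YES case, $k$ independent light forms vanish at a point of the type in (16).

In the NO case, $Q(\omega)\ge s^2$ whenever $k$ forms vanish at $\omega$. If $N-1$ heavy forms vanish, the last one equals $s$. Otherwise at least $j+1$ light forms vanish. The second consequence above then gives $|s|\le2^{\operatorname{poly}}\eta\|x\|\le\|x\|$.

Change coordinates to $v=(s,\delta z,\delta z',\delta x)$, with $\delta$ small enough that

$$s^2\le\|v\|^2\le s^2+\sigma Q(\omega).$$

Let the columns of $A$ be the coefficient vectors of the forms in these coordinates. Then $A$ has $k+1$ rows, has full row rank, and satisfies $\|A^Tv\|^2=Q(\omega)$. Therefore

$$\frac1{N+\sigma}\le\|A-A_k\|_F^2=\min_{v\ne0}\frac{Q(\omega)}{\|v\|^2}\le\frac{1+\sigma}N.$$

It suffices to consider selections of $k$ independent columns, since enlarging the span cannot increase the error. If their span has normal $v$, the squared error is $Q(\omega)/\|v\|^2$. In the YES case, some selection has squared error at most $(1+\sigma)/N$. In the NO case, every selection has squared error at least $1/(1+\sigma)$. Since $N\ge(1-2\sigma)(k+1)$, taking $\sigma$ small proves the theorem. ∎

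### Proof of Theorem 4

Following [ABSS], form the system $\Lambda c=y$ with equations

$$\sum_ac_{wa}=1\quad(w\in W),\qquad \sum_{b:\pi_{uw}(b)=a}c_{ub}=c_{wa}\quad(uw\in\mathcal E,\ a\in\mathcal A).$$

A perfect labeling gives a $0/1$ solution supported on $s=|U|+|W|\le2|U|$ independent columns.

Conversely, take any real solution. Label each $w$ by some $a$ with $c_{wa}\ne0$. Label each $u$ uniformly among the $n_u$ labels with $c_{ub}\ne0$. Each edge at $u$ is satisfied with probability at least $1/n_u$. In the NO case, convexity gives $\sum_un_u\ge|U|/\sigma$.

Put $m=\lfloor|U|/\sigma\rfloor$, so that $s\le3\sigma m$ for small $\sigma$. Apply Lemma 8 with $p=m-1$, and set $V=G^T\Lambda$ and $y'=G^Ty$. In the YES case, $y'$ is the sum of $s$ independent columns of $V$. In the NO case, $y'$ is outside the span of any $m-2$ columns.

Let $k=k(m)$ and $N=k-s$. By (15), we can construct $z_1,\dots,z_{N-1}$ that span $\mathbb R^{m-1}$ together with any $s$ independent columns of $V$. Put $z_N=-\sum_{i<N}z_i$. For $\eta$ small enough, define

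$$X=\begin{pmatrix}(k/\sigma)V&\eta z_1&\cdots&\eta z_N\\0&1&\cdots&1\end{pmatrix},\qquad v=\binom{y'}1.$$

For nonsingular $M_S$, let

$$f(S)=v^TM_S^{-1}v=\min\{\|c\|^2:X_Sc=v\}.$$

In the YES case, select the $s$ solution columns and the last $N$ columns. They have rank $m$. The coefficients $\sigma/k$ and $1/N$ give

$$f(S)\le s\sigma^2/k^2+1/N\le(1+O(\sigma))/k.$$

In the NO case, suppose first that $S$ uses at least $m-1$ columns from the first block. Then it uses at most $k-m+1$ other columns. Their coefficients sum to $1$, so $f(S)\ge1/(k-m+1)$. Otherwise, $y'$ is at distance at least $2^{-\operatorname{poly}}$ from the span of the selected columns of $V$. Our choice of $\eta$ then forces $f(S)\ge1$.

Finally, let $T=[v,\delta e_1,\dots,\delta e_{m-1}]$ and output $T^{-1}X$. For this instance, the trace of the inverse information matrix is

$$\operatorname{tr}(T^TM_S^{-1}T)=f(S)+\delta^2\sum_{i<m}(M_S^{-1})_{ii}.$$

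For $\delta$ small enough, the second term is at most $\sigma/k$ for every nonsingular $M_S$. The gap is $(1-O(\sigma))k/(k-m+1)$. ∎

## 7. Proof of Theorem 5

The previous proof relies on rescaling rows, which leaves $X_S^{-1}X$ unchanged. We instead chain copies of a hard instance, in the spirit of the longest-path reduction of [BHK].

Take a simple graph on $s\ge3$ vertices with distinguished vertices $\alpha\ne\beta$. Deciding whether it has a Hamiltonian path from $\alpha$ to $\beta$ is NP-hard. Put $\rho=1+1/s$ and take $N=s^C$ copies of the graph, where $C$ is a large constant. Give each vertex of each copy a variable $z_v$, and impose the constraints

$$z_{v'}=\rho z_v\ \text{ for each ordered adjacent pair in a copy},\qquad z_{\alpha_{i+1}}=\rho^{-(s-1)}z_{\beta_i}\ \text{ for }i<N.$$

Write them as $\Lambda z=0$, with $m-1$ rows. Then $N\le m\le Ns^2$. Let

$$V=\begin{pmatrix}\Lambda&I\\\mathbf1^T&0\end{pmatrix},$$

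and call the columns of the identity block *slack columns*. Obtain $X$ by appending $m^5$ copies of $e_m$ to $V$. For a basis $S$, put $f(S)=\|X_S^{-1}e_m\|^2$. Then

$$m^5f(S)\le\|X_S^{-1}X\|_2^2\le\|X_S^{-1}X\|_F^2=m^5f(S)+\|X_S^{-1}V\|_F^2.\tag{17}$$

**A Hamiltonian path exists.** Concatenate its copies into a path through all $Ns$ vertices. Let $S$ consist of all vertex columns and the slack columns of all constraints off this directed path. This gives $m$ columns.

Products of consecutive multipliers along the path lie in $[1/3,3]$. Substituting along the path and then using the last row shows that $X_S$ is invertible and that $X_S^{-1}$ has entries $O(1)$. So $\|X_S^{-1}V\|_F^2=O(m^3)$.

For the right-hand side $e_m$, we get $0<z_v\le3/(Ns)$, and all slack coefficients are $O(1/(Ns))$. Hence $f(S)=O(m/(Ns)^2)=O(1/N)$. By (17), both objectives are $O(m^5/N)$.

**No Hamiltonian path exists.** If $S$ contains a copy of $e_m$, then $f(S)=1$. Otherwise let $z$ be the vertex part of $X_S^{-1}e_m$, extended by zeros. Then $\sum z_v=1$. Call a constraint *tight* if $z$ satisfies it. The two ends of a tight constraint are both zero or both nonzero, and the slack column of every other constraint lies in $S$.

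Tight constraints connect the support of $z$. If they did not, some nonzero combination $z'$ of the restrictions of $z$ to the components would have sum zero. Then $(z',-\Lambda z')$ would be a dependence among the columns of $S$.

The support therefore meets an interval of copies, and the links between these copies are tight. Within each copy, the support is connected by tight constraints. In an interior copy, a simple tight path joins $\alpha_i$ to $\beta_i$. It has at most $s-2$ edges, so

$$|z_{\alpha_{i+1}}|\le|z_{\alpha_i}|/\rho.$$

In every copy of the interval after the first, all entries satisfy $|z_v|\le3|z_{\alpha_i}|$. Thus

$$1\le\|z\|_1\le\Big(s+3s\sum_{i\ge0}\rho^{-i}\Big)\|z\|_\infty\le7s^2\|z\|_\infty,$$

and $f(S)\ge1/(49s^4)$.

By (17), the gap is $\Omega(N/s^4)=\Omega(s^{C-4})$ in both norms. Since $m\le s^{C+2}$, it exceeds $m^{1-\varepsilon}$ for large $C$ and $s$. ∎
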